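\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\renewcommand{\thefthm}{\Alph{fthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gu}{\mathfrak u}
\newcommand{\gp}{\mathfrak p}
\newcommand{\M}{\mathcal M}
\newcommand{\SW}{\mathsf{SW}}
\newcommand{\WS}{\mathsf{WS}}
\newcommand{\Irr}{\mathsf{Irr}\,}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\sa}{\mathsf a}
\newcommand{\bk}{\mathbf k}
\newcommand{\bs}{\mathbf s}

\title{Kostka polynomials of $G(\ell,p,m)$\\ attached to arbitrary symbols}
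\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shoji attached Kostka functions to the group $G(\ell,1,m)$ and a choice of symbols, and conjectured that they are polynomials with non-negative coefficients. Kato [arXiv:2404.06268] established this for the limit symbols. We prove it for all symbols of step $r\ge1$, with real parameters allowed, and also for the groups $G(\ell,p,m)$. The polynomials are graded multiplicities in a Kostka system, and they do not depend on the total order used to define them. For integral symbols their degrees are bounded by the $\sa$-function. The hypothesis $r\ge1$ is sharp.
\end{abstract}

\section*{Introduction}
The Green functions of a finite reductive group are computed by the Lusztig--Shoji algorithm, whose input is a Weyl group together with an ordered subdivision of its irreducible characters. For classical groups the subdivision is read off from symbols. Malle \cite{Mal95} and Shoji \cite{Sho01,Sho02} extended symbols to the imprimitive complex reflection groups, and Shoji defined Kostka functions $K^\pm$ for them. By construction these are only rational functions. Shoji conjectured that they are polynomials with non-negative integer coefficients \cite[Conjecture 5.5]{Sho01}, and expected the same for $G(\ell,p,m)$ \cite[\S4]{Sho02}. Even their independence of an auxiliary total order is recorded as unknown in \cite[Remarks 3.11]{Sho18b}.

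For $\ell=2$, many cases follow from the generalized and exotic Springer correspondences (see \cite{Kat15,Kat17}). For $\ell>2$, work has concentrated on the limit symbols of \cite{Sho04}. There the positivity of $K^-$ is due to \cite{FI18,Hu18,Sho18a}, and Kato \cite{Kat24} realized both $K^-$ and $K^+$ by graded modules, which gave the positivity of $K^+$. The case of step one with singleton similarity classes is closely related to the wreath Macdonald positivity of \cite{BF14}, which we do not use.

Here we treat all symbols at once. Fix $\ell\ge2$, $m\ge1$ and a divisor $p$ of $\ell$. A \emph{symbol datum} consists of a real number $r>0$, the \emph{step}, and $\bs=(s_k)\in\R^{\Z/\ell\Z}$ with $s_{k+\ell/p}=s_k$. The last condition is empty for $p=1$. The datum determines a preorder $\preceq$ on $\Irr G(\ell,p,m)$ whose equivalence classes are the similarity classes of symbols (\S\ref{ss:symbols}). We put
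$$A_p:=\C G(\ell,p,m)\ltimes\C[X_1,\dots,X_m],\qquad \deg X_i=1,$$
and write $L_\chi$ for its simple graded modules.

\begin{fthm}[$\doteq$ Theorem \ref{thm:K}]\label{fA}
Let $r\ge1$. For each $\chi\in\Irr G(\ell,p,m)$ there is a finite-dimensional graded $A_p$-module $K_\chi$ with head $L_\chi$ such that:
\begin{enumerate}
\item every other composition factor $L_\psi$ satisfies $\psi\prec\chi$;
\item $\ext^\bullet_{A_p}(K_\chi,L_\psi)=0$ unless $\psi\succeq\chi$.
\end{enumerate}
\end{fthm}

\begin{fthm}[$\doteq$ Theorem \ref{thm:pos} + Theorem \ref{thm:deg}]\label{fB}
Let $r\ge1$. The Kostka functions $K^\pm_{\psi,\chi}(q)$ are the graded multiplicities in the modules of Theorem \ref{fA}, taken for the given datum and for its dual. In particular,
$$K^-_{\psi,\chi}(q),\ K^+_{\psi,\chi}(q)\in\Z_{\ge0}[q],$$
and they do not depend on the total order. If $r$ and $\bs$ are integral, then $\deg K^\pm_{\psi,\chi}\le\sa(\chi)$, so that the modified functions $q^{\sa(\chi)}K^\pm_{\psi,\chi}(q^{-1})$ also lie in $\Z_{\ge0}[q]$.
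\end{fthm}

This proves Shoji's positivity conjecture for every positive step. Polynomiality fails for each $0<r<1$ and suitable $\bs$, and positivity fails for $r=0$ (\S\ref{ss:sharp}). The limit symbols are the case $p=1$, $r\gg0$, $s_k=-kr/\ell$ $(0\le k<\ell)$, where we recover the realization and positivity theorem of \cite{Kat24}. The case $r=1$ includes Malle's symbols, and gives Kostka systems for Lusztig's families in types $\mathsf B$ and $\mathsf D$. This is the setting of Geck--Malle \cite{GM99}, for which such systems were asked for in the introduction of \cite{Kat15}. We do not treat the twisted cosets considered in \cite{Sho02}.

Following \cite{Kat24}, we pass from $A_1$ to a parahoric Lie algebra by Schur--Weyl duality. The highest weight structure used there, taken from \cite{FKMO,FKM23}, belongs to one particular order. We replace it by a statement with a continuous parameter.

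\begin{fthm}[$\doteq$ Theorem \ref{thm:tri}]\label{fC}
Let $\gn\subset\mathfrak{sl}_n[z]$ be the nilradical of an Iwahori subalgebra. For every $\xi\in\R^n$ there is a finite-dimensional module $\M(\xi)$, generated by a vector of weight $\xi$, whose weights are dominated by $\xi$, while all weights of $H_\bullet(\gn,\M(\xi))$ dominate $\xi$.
\end{fthm}

Up to a shift of weights, the $\M(\xi)$ are generalized Weyl modules with characteristics in the sense of Feigin--Makedonskyi \cite{FM17} (see also \cite{FMO18}). The wall-crossing sequences of \S\ref{ss:wall} are their decomposition procedure, which we prove in the form that we need. Our contribution is the homological estimate in Theorem \ref{fC}, obtained by sending $\xi$ to infinity, and the observation that every symbol datum with $r\ge1$ amounts to a real shift of the weights.

Section one fixes the notation. Section two is devoted to Theorem \ref{fC}, and section three to the Schur--Weyl functors. Theorems \ref{fA} and \ref{fB} are proved in section four, and section five contains examples.

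\section{Preliminaries}
The ground field is $\C$. Graded modules are bounded below and have finite-dimensional graded pieces. The symbols $\hom$ and $\ext$ denote sums over all grading shifts. Standard basis vectors are written $\ve_i$, and $|\xi|$ is the Euclidean norm of $\xi\in\R^n$.

\subsection{The algebra $A$}
Let $W:=G(\ell,1,m)=\Sym_m\ltimes\mu_\ell^m$, where $(\zeta_1,\dots,\zeta_m)\in\mu_\ell^m$ multiplies $X_i$ by $\zeta_i$. Put $A:=A_1$ and $W_p:=G(\ell,p,m)$. We call the elements of $\Z/\ell\Z$ \emph{colors}. For $\bk\in(\Z/\ell\Z)^m$, let $1_\bk$ be the idempotent of the character $\prod_i\zeta_i^{k_i}$. Then $X_i1_\bk=1_{\bk+\ve_i}X_i$.

For an $\ell$-partition $\la=(\la^{(0)},\dots,\la^{(\ell-1)})$ of $m$, the simple $W$-module $L_\la$ is induced from the product of the Specht modules of the $\la^{(k)}$, the $k$-th one being placed in color $k$. The one-row partition labels the trivial Specht module. The dual of $L_\la$ is $L_{\la^\vee}$, where $(\la^\vee)^{(k)}=\la^{(-k)}$. In general $\chi^\vee$ denotes the dual of $\chi\in\Irr W_p$.

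The projective cover of $L_\chi$ is $P_\chi=\C[X]\otimes L_\chi$. We write $[M:L_\chi]_q$ for graded multiplicities. A minimal projective resolution of a graded $A_p$-module $M$ gives
\begin{equation}\label{eq:tor}
\ext^i_{A_p}(M,L_\chi)=\hom_{W_p}\bigl(\mathrm{Tor}_i^{\C[X]}(\C,M),L_\chi\bigr).
\end{equation}

\subsection{Symbols}\label{ss:symbols}
The \emph{symbol} of $\la$ is the multiset $\{\la^{(k)}_i+s_k-ri\}_{k,\,i\ge1}$. Let $n_\la(y)$ be the number of its entries that are at least $y$, and set
\begin{equation}\label{eq:a}
\sa(\la):=\int_\R\left[\binom{n_\la(y)}2-\binom{n_\emptyset(y)}2\right]dy .
\end{equation}
For a sufficiently long truncation of the symbol, this is the sum of $\min(y,y')$ over all pairs of entries, minus the same sum for the empty $\ell$-partition. Shoji's symbols whose $k$-th row is based on $s'_k+(m_k-1)r,\dots,s'_k+r,s'_k$ (see \cite[\S1]{Sho18b}) correspond to $s_k=s'_k+rm_k$. Thus all defects are included.

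The box in row $i$ and column $j$ of $\la^{(k)}$ has \emph{content} $s_k+j-ri$. We write $\mu\preceq\la$ if, for every $\gamma\in\R$, the number of boxes of content less than $\gamma$ in $\mu$ is at most that in $\la$. We write $\mu\sim\la$ if the two multisets of contents agree, and $\mu\prec\la$ if $\mu\preceq\la$ and $\mu\not\sim\la$.

\begin{lem}\label{lem:a}
We have $\mu\sim\la$ if and only if the symbols of $\mu$ and $\la$ agree. If $\mu\prec\la$, then $\sa(\mu)<\sa(\la)$.
\end{lem}
\begin{proof}
Adding a box of content $c$ moves one entry from $c-1$ to $c$. Hence $n_\la-n_\emptyset$ is the sum of the indicator functions of $(c-1,c]$ over the boxes. This proves the first claim.

If $\mu\prec\la$, then $\Phi(y):=\int_y^\infty(n_\mu-n_\la)$ is non-negative, non-zero and compactly supported. It is piecewise linear, with breaks among the entries of the two symbols. Integrating by parts,
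$$\sa(\la)-\sa(\mu)=\frac12\int\Phi'\cdot(n_\la+n_\mu-1)\,dy=\frac12\sum_y\Phi(y)>0,$$
where $y$ runs over the entries of both symbols.
\end{proof}

Tensoring with the characters of $W/W_p$ shifts the colors by multiples of $\ell/p$, and so preserves contents. By Clifford theory, $\preceq$ and $\sa$ therefore descend to $\Irr W_p$: we treat $\chi$ as any $\la$ such that $L_\chi\subset L_\la$.

The \emph{dual datum} is $(r,\check\bs)$ with $\check s_k=s_{-k}$. The map $\chi\mapsto\chi^\vee$ carries $\preceq$ and $\sa$ to their analogues for the dual datum.

\subsection{The Lusztig--Shoji algorithm}
An ordered subdivision of $\Irr W_p$ into blocks is \emph{admissible} if $\psi\sim\chi$ forces $\psi$ and $\chi$ into the same block, and $\psi\prec\chi$ forces $\psi$ into a strictly earlier block. By Lemma \ref{lem:a}, the similarity classes listed in any order compatible with $\sa$ form an admissible subdivision. So do the level sets of $\sa$.

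Put $\Omega_{\psi,\chi}:=[P_\chi:L_\psi]_q$. As $\Omega$ is the identity modulo $q$, each admissible subdivision gives a unique factorization
\begin{equation}\label{eq:LS}
\Omega=K^-\cdot\Lambda\cdot{}^{\mathtt t}K^+
\end{equation}
in which $\Lambda$ is block diagonal, and $K^\pm_{\psi,\chi}=\delta_{\psi,\chi}$ unless $\psi$ lies in a strictly earlier block than $\chi$. The entries of $K^\pm$ are Shoji's Kostka functions, up to the conventions for the labels and for the sign $\pm$ (\cite[Theorem 5.4]{Sho01}; see \cite[Theorem 2.10]{Kat15} for this normalization).

We define $K_\chi$ as the largest graded quotient of $P_\chi$ whose part of positive degree contains only modules $L_\psi$ with $\psi\prec\chi$. The same module for the dual datum is written $\check K_\chi$.

\subsection{The quantum Bruhat graph}
Place $1,\dots,n$ in this order on an oriented circle. By an \emph{arc} we mean an open, positively oriented arc. For $i<j$, draw an edge $w\to w(i\,j)$ in $\Sym_n$, labelled $(i,j)$, if there is no $i<k<j$ with $w(k)$ on the arc from $w(i)$ to $w(j)$. This is the quantum Bruhat graph \cite[Proposition 3.6]{Len12}. On functions $f:\Sym_n\to\R$ we define
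$$(R_{ij}f)(w):=\begin{cases}f(w)+f(w(i\,j))&\text{if $w\to w(i\,j)$ is an edge,}\\ f(w)&\text{otherwise.}\end{cases}$$
A \emph{reflection order} is a total order on the labels in which $(i,k)$ lies between $(i,j)$ and $(j,k)$ whenever $i<j<k$.

\begin{thm}[Brenti--Fomin--Postnikov {\cite[\S4, \S6]{BFP99}}]\label{thm:BFP}\leavevmode
\begin{enumerate}
\item The operators attached to disjoint pairs commute, and $R_{ij}R_{ik}R_{jk}=R_{jk}R_{ik}R_{ij}$ for $i<j<k$.
\item Given a reflection order and $w,w'\in\Sym_n$, there is exactly one directed path from $w$ to $w'$ with increasing labels.
\end{enumerate}
\end{thm}

\section{Modules of the Iwahori algebra}
\subsection{The modules $\M(\xi)$}
Let $n\ge2$. For $a\ne b$ in $\{1,\dots,n\}$, put $x_{ba}:=E_{ba}$ if $b>a$ and $x_{ba}:=zE_{ba}$ if $b<a$. Let $\gn\subset\mathfrak{sl}_n[z]$ be spanned by the $z^ix_{ba}$ $(i\ge0)$ and the $z^ih$ ($i\ge1$, $h$ traceless diagonal). Put $\mathfrak b:=\mathfrak h\oplus\gn$, where $\mathfrak h\subset\mathfrak{gl}_n$ consists of the diagonal matrices. The weight of $x_{ba}$ is $\ve_b-\ve_a$. For distinct $a,b,c$ we have
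$$[x_{cb},x_{ba}]=\begin{cases}x_{ca}&\text{if $b$ is on the arc from $a$ to $c$,}\\ zx_{ca}&\text{otherwise.}\end{cases}$$
The \emph{height} of $z^iE_{ba}$ is $ni+b-a$. It defines a positive grading of $\gn$.

For $\xi\in\R^n$ put $e_{ba}(\xi):=\#\{d\in\Z\mid 0<d<\xi_a-\xi_b\}$. Let $\M(\xi)$ be the $\mathfrak b$-module generated by a vector $v$ of weight $\xi$ and height zero, subject to
\begin{equation}\label{eq:rel}
z^ih\cdot v=0\quad(i\ge1),\qquad x_{ba}^{\,e_{ba}(\xi)+1}v=0\quad(a\ne b).
\end{equation}
If $\xi$ and $\eta$ have the same numbers $e_{ba}$, then $\M(\eta)$ is the twist of $\M(\xi)$ by the character $\eta-\xi$. This applies to $\eta=\tau\xi$ for $\tau<1$ close to $1$, and to all points sufficiently near such an $\eta$.

If $e_{ba}(\xi)=0$, then every $z^ix_{ba}$ kills $v$, as one sees by applying $z^ih$ to $x_{ba}v$. By the PBW theorem, $\M(\xi)$ is therefore spanned by the products of elements $z^ix_{ba}$ with $\xi_a>\xi_b$, applied to $v$. In particular,
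\begin{equation}\label{eq:top}
\text{the $\xi$-weight space of $\M(\xi)$ is $\C v$.}
\end{equation}

\begin{lem}\label{lem:sl3}
Let $P,Q$ be operators that commute with $Z:=[P,Q]$, and suppose that $P^{\alpha+1}v=Q^{\beta+1}v=0$. A monomial in $P,Q,Z$ kills $v$ if its degree in $P$, or its degree in $Q$, exceeds $\alpha+\beta$. Here $Z$ has degree one in each.
\end{lem}
\begin{proof}
These relations present the simple $\mathfrak{gl}_3$-module of highest weight $(\alpha+\beta,\beta,0)$ over the lower triangular nilpotent subalgebra. A monomial of bidegree $(i,j)$ produces the weight $(\alpha+\beta-i,\beta+i-j,j)$. All weights of that module have entries in $[0,\alpha+\beta]$.
\end{proof}

\subsection{Wall-crossing}\label{ss:wall}
We call $\xi$ \emph{generic} if no difference $\xi_a-\xi_b$ $(a\ne b)$ is an integer. We call it a \emph{wall point} if exactly one unordered pair has an integral difference, and this difference is non-zero. In that case we write $\xi_a-\xi_b=d\ge1$.

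Let $\xi^\pm$ be nearby generic points with $\pm(\xi^\pm_a-\xi^\pm_b-d)>0$. Up to twist, $\M(\xi^-)=\M(\xi)$. Let $\M^+$ be the twist of $\M(\xi^+)$ whose generator has weight $\xi$, and let $\xi'$ be obtained from $\xi$ by exchanging $\xi_a$ and $\xi_b$. The wall point is \emph{blocked} if some $c$ on the arc from $a$ to $b$ satisfies $\xi_b<\xi_c<\xi_a$.

\begin{prop}[cf. \cite{FM17}]\label{prop:wall}
All the modules $\M(\xi)$ are finite-dimensional. At a blocked wall point we have $\M^+=\M(\xi)$. At any other wall point there is an exact sequence of $\mathfrak b$-modules
\begin{equation}\label{eq:ses}
0\longrightarrow\M(\xi')\longrightarrow\M^+\longrightarrow\M(\xi)\longrightarrow0,
\end{equation}
whose first map sends the generator to $x_{ba}^dv$.
\end{prop}

\begin{proof}
The module $\M(\xi)$ is the quotient of $\M^+$ by the submodule generated by $u:=x_{ba}^dv$, a vector of weight $\xi'$.

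\emph{Step 1: the blocked case.} Let $c\ne a,b$. Put $t:=\xi_c-\xi_b\notin\Z$, and write $[y]:=\max(0,\lfloor y\rfloor)$. In $\M^+$ we have
$$e_{ba}=d,\quad e_{ab}=0,\quad e_{bc}=[t],\quad e_{cb}=[-t],\quad e_{ac}=[t-d],\quad e_{ca}=[d-t].$$
If $c$ blocks, then $x_{ba}=[x_{bc},x_{ca}]$ and $[t]+[d-t]=d-1$. So $u=0$ by Lemma \ref{lem:sl3}.

\emph{Step 2: the relations on $u$.} Assume now that the wall point is not blocked. We check that $u$ satisfies the relations (\ref{eq:rel}) of $\M(\xi')$. Root vectors involving neither $a$ nor $b$ commute with $x_{ba}$, and cause no difficulty. We have $x_{ba}u=0$, and $x_{ab}^du=0$ by (\ref{eq:top}). For $i\ge1$,
$$0=(z^{i-1}x_{ab})\,x_{ba}^{d+1}v=-d(d+1)\,(z^ix_{ba})\,x_{ba}^{d-1}v .$$
Since $z^ih\cdot u$ is a multiple of $(z^ix_{ba})x_{ba}^{d-1}v$, it vanishes. It remains to show, for each $c\neq a,b$, that $u$ is killed by
$$\text{(i) }x_{cb}^{[d-t]+1},\qquad\text{(ii) }x_{ac}^{[t]+1},\qquad\text{(iii) }x_{ca}^{[-t]+1}\text{ and }x_{bc}^{[t-d]+1}.$$

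(i) If $t<0$, apply Lemma \ref{lem:sl3} to $x_{cb},x_{ba}$, for which $\alpha+\beta=[d-t]$. If $t>0$, then $x_{cb}v=0$. So $x_{cb}^ju$ is zero or a multiple of $x_{ba}^{d-j}Z^jv$, where $Z=[x_{cb},x_{ba}]\in\{x_{ca},zx_{ca}\}$. For $t>d$ we have $Zv=0$. For $0<t<d$, the index $c$ is off the arc from $a$ to $b$. Hence $Z=x_{ca}$ and $Z^{[d-t]+1}v=0$.

(ii) If $t>d$, apply Lemma \ref{lem:sl3} to $x_{ba},x_{ac}$, for which $\alpha+\beta=[t]$. If $t<d$, then $x_{ac}v=0$. So $x_{ac}^ju$ is zero or a multiple of $x_{ba}^{d-j}Z^jv$, where $Z=[x_{ba},x_{ac}]\in\{x_{bc},zx_{bc}\}$. For $t<0$ we have $Zv=0$. For $0<t<d$ we have $Z=x_{bc}$ and $Z^{[t]+1}v=0$.

(iii) Suppose that $c$ is off the arc from $a$ to $b$. Then $x_{ca}=[x_{cb},x_{ba}]$ and $x_{bc}=[x_{ba},x_{ac}]$. Both relations follow from Lemma \ref{lem:sl3} by counting the degree in $x_{ba}$.

Suppose that $c$ is on the arc. Then $x_{ba}=[x_{bc},x_{ca}]$, and $t>d$ or $t<0$. If $t>d$, then $x_{ca}u=x_{ba}^dx_{ca}v=0$, and $x_{bc}^{[t-d]+1}u=0$ by Lemma \ref{lem:sl3} with $\alpha+\beta=[t]$. If $t<0$, then likewise $x_{bc}u=0$, and $x_{ca}^{[-t]+1}u=0$ by Lemma \ref{lem:sl3} with $\alpha+\beta=[d-t]$.

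Thus (\ref{eq:ses}) is defined and right exact.

\emph{Step 3: an upper bound.} Consider the alcoves of the chamber $\zeta_1>\dots>\zeta_n$, that is, the connected components of its set of generic points. Let $C_0$ be the alcove with $\zeta_1-\zeta_n<1$. For an alcove $C\ni\zeta$, put $f_C(w):=\dim\M(w\zeta)$, where $(w\zeta)_{w(i)}=\zeta_i$. Then $f_{C_0}$ is the constant function $\mathbf 1$. Suppose that $C^+$ is reached from $C^-$ by crossing a wall $\zeta_i-\zeta_j=d$ $(i<j)$ \emph{outward}, meaning in the direction of increasing $\zeta_i-\zeta_j$. Steps 1 and 2 give
\begin{equation}\label{eq:ineq}
f_{C^+}\le R_{ij}f_{C^-}.
\end{equation}
In particular all dimensions are finite. It remains to prove that (\ref{eq:ineq}) is an equality.

A gallery that starts at $C_0$ and stays in the chamber is minimal if and only if all of its crossings are outward. Hence the given crossing belongs to a minimal gallery from $C_0$ to $C_0+\varpi$, for any sufficiently dominant $\varpi\in\Z^n$. Let $\Pi$ be the product of the operators $R_{ij}$ along this gallery, with later crossings on the left. Then $f_{C_0+\varpi}\le\Pi\mathbf 1$.

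Any two minimal galleries with the same ends are related by braid moves. In a move of length three, the labels are $(i,j),(i,k),(j,k)$ or the reverse, because all three walls are crossed outward. By Theorem \ref{thm:BFP}(1), $\Pi$ does not depend on the gallery. It is therefore a product of operators $\Pi_k$ attached to the translations by $\omega_k=\ve_1+\dots+\ve_k$, where $\Pi_k$ occurs $\varpi_k-\varpi_{k+1}$ times.

A straight path from a general $\zeta\in C_0$ to $\zeta+\omega_k$ shows that $\Pi_k$ is the product of the $R_{ij}$ with $i\le k<j$, arranged from left to right by increasing $\zeta_i-\zeta_j$. Appending reflection orders of $\Sym_k$ and of $\Sym_{n-k}$ gives a reflection order of $\Sym_n$. By Theorem \ref{thm:BFP}(2) for these three groups, $k!\,(n-k)!\,\Pi_k\mathbf 1=n!\,\mathbf 1$. Consequently
$$\Pi\mathbf 1=\prod_{k=1}^{n-1}\binom nk^{\varpi_k-\varpi_{k+1}}\cdot\mathbf 1.$$

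\emph{Step 4: a lower bound.} We use the fusion product \cite{FL99}. Form the tensor product of evaluation modules $\wedge^k\C^n$ at distinct non-zero points, with $\varpi_k-\varpi_{k+1}$ factors $\wedge^k\C^n$. It is a simple $\gn$-module, since $\gn\supset z\,\mathfrak{sl}_n[z]$. Let $v$ be the tensor product of the vectors $\ve_{w(1)}\wedge\dots\wedge\ve_{w(k)}$.

For $\zeta\in C_0+\varpi$, the number of tensor factors of $v$ that are not killed by $x_{ba}$ is $e_{ba}(w\zeta)$, and $x_{ba}^2$ kills each factor. Also $z^ih\cdot v\in\C v$. Hence the associated graded module for the filtration by height, generated from $v$, is a quotient of $\M(w\zeta)$ over $\gn$. This gives $f_{C_0+\varpi}\ge\Pi\mathbf 1$.

Each $R_{ij}-\mathrm{id}$ has non-negative entries, so a strict inequality in (\ref{eq:ineq}) would persist to the end of the gallery. Hence (\ref{eq:ineq}) is an equality, and the first map of (\ref{eq:ses}) is injective.
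\end{proof}

\subsection{Weights and homology}
Let $\sigma_i(\xi)$ be the sum of the $i$ largest entries of $\xi$. For $\eta,\xi\in\R^n$ with the same sum of entries, we write $\eta\le\xi$ if $\sigma_i(\eta)\le\sigma_i(\xi)$ for all $i$. Equivalently, $\sum_a\max(0,\eta_a-\gamma)\le\sum_a\max(0,\xi_a-\gamma)$ for all $\gamma\in\R$. This implies $\min_a\eta_a\ge\min_a\xi_a$. It also implies $|\eta|\le|\xi|$, with equality only for $\eta\in\Sym_n\xi$.

We need a stronger relation as well. Put
$$\nu_\gamma(\xi):=\sum_a\max(0,\lceil\xi_a-\gamma\rceil),$$
and write $\eta\preceq\xi$ if the sums of entries agree and $\nu_\gamma(\eta)\le\nu_\gamma(\xi)$ for all $\gamma$. Averaging $\gamma$ over a unit interval shows that $\eta\preceq\xi$ implies $\eta\le\xi$. We write $\eta\prec\xi$ if $\eta\preceq\xi$ and $|\eta|<|\xi|$.

\begin{thm}\label{thm:tri}
Let $\xi\in\R^n$.
\begin{enumerate}
\item Every weight $\eta\ne\xi$ of $\M(\xi)$ satisfies $\eta\prec\xi$.
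\item Every weight $\eta$ of $H_\bullet(\gn,\M(\xi))$ satisfies $\eta\succeq\xi$.
\end{enumerate}
\end{thm}

\begin{proof}
We first prove the weaker statements $\eta\le\xi$ in (1) and $\eta\ge\xi$ in (2). These are closed conditions. By the remark after (\ref{eq:rel}), we may therefore assume that the differences $\xi_a-\xi_b$ $(a<b)$ are non-zero and have pairwise irrational ratios.

We treat all the points $\tau\zeta$ with $\tau>0$ and $\zeta\in\Sym_n\xi$ together. They are generic, except at a sequence of values $0<\tau_1<\tau_2<\cdots$ tending to infinity, where they are wall points. Put $\tau_0:=0$. On each interval $(\tau_i,\tau_{i+1}]$, the module $\M(\tau\zeta)$ is constant up to twist. For $\tau>\tau'$ and $\delta:=(\tau-\tau')\zeta$, the subadditivity of the $\sigma_i$ gives
\begin{equation}\label{eq:mono}
\eta\le\tau'\zeta\ \Rightarrow\ \eta+\delta\le\tau\zeta,\qquad\qquad
\eta+\delta\ge\tau\zeta\ \Rightarrow\ \eta\ge\tau'\zeta .
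\end{equation}

For $\tau\le\tau_1$ the module $\M(\tau\zeta)$ is one-dimensional. Proposition \ref{prop:wall} and the first implication in (\ref{eq:mono}) now prove the weak form of (1), by ascending induction on the interval containing $\tau$.

For (2), we prove by induction on $D$ that, for all $\tau$ and $\zeta$, the weights of $H_\bullet(\gn,\M(\tau\zeta))$ in height at most $D$ are $\ge\tau\zeta$. There is nothing to prove for $D<0$.

Let $\gn'\subset\gn$ be the subalgebra spanned by the $z^ih$ and by the $z^ix_{ba}$ with $\zeta_b>\zeta_a$. For $\tau\gg0$, the relations (\ref{eq:rel}) with $\zeta_a>\zeta_b$ have height greater than $D$. So $\M(\tau\zeta)$ agrees with $U(\gn)\otimes_{U(\gn')}\C v$ in height at most $D$. By Shapiro's lemma, its homology in this range is that of $\gn'$ with coefficients in $\C v$. The weights of the latter are obtained from $\tau\zeta$ by adding roots $\ve_b-\ve_a$ with $\zeta_b>\zeta_a$, and so they are $\ge\tau\zeta$.

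Now we descend in $\tau$. Suppose that the claim holds for $\tau>\tau_i$, where $i\ge1$, and consider the wall point $\tau_i\zeta$. By the second implication in (\ref{eq:mono}), the weights of $H_\bullet(\gn,\M^+)$ in height at most $D$ are $\ge\tau_i\zeta$. In the blocked case this is the claim at $\tau_i$. Otherwise (\ref{eq:ses}) gives an exact sequence
$$H_j(\gn,\M^+)\longrightarrow H_j(\gn,\M(\tau_i\zeta))\longrightarrow H_{j-1}(\gn,\M(\tau_i\zeta')),$$
with $\zeta'\in\Sym_n\zeta$. The heights in the last term are raised by the height of $x_{ba}^d$, which is positive. That term is thus covered by the induction on $D$, and the claim holds at $\tau_i$. By (\ref{eq:mono}) it holds on $(\tau_{i-1},\tau_i]$. This proves the weak form of (2).

Let $\xi$ be arbitrary again. For $0<\epsilon<1$, the function $\phi(y):=(1-\epsilon)\lceil y-\gamma\rceil+\epsilon y$ is strictly increasing and satisfies $\phi(y+1)=\phi(y)+1$. Applied to all entries, it preserves the numbers $e_{ba}$. The resulting twist from $\M(\xi)$ to $\M(\phi(\xi))$ sends a weight $\eta$ to $\phi(\eta)$. So $\phi(\eta)\le\phi(\xi)$ in case (1), and $\phi(\eta)\ge\phi(\xi)$ in case (2). Letting $\epsilon\to0$ gives the required inequalities for $\nu_\gamma$.

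Finally, let $\xi+\beta$ be a weight of $\M(\xi)$ with $\beta\ne0$. For $\tau<1$ close to $1$, the weak form of (1) gives $|\tau\xi+\beta|\le|\tau\xi|$, that is, $2\tau(\xi,\beta)+|\beta|^2\le0$. Hence $(\xi,\beta)<0$ and $|\xi+\beta|<|\xi|$.
\end{proof}

\section{The Schur--Weyl functors}
In this section $p=1$. The functors below come from the duality of \cite{FKM22,Kat24}. We prove the properties that we use. One of the functors is defined on modules that need not be polynomial, and this lets us compare extension groups directly.

Fix a large real number $\varkappa$, and define integers $n_k$ by
\begin{equation}\label{eq:align}
\varkappa\le s_k+n_k<\varkappa+1 .
\end{equation}
In particular $n_k>m$. Put $n:=\sum_kn_k$. We identify $\{1,\dots,n\}$ with the set of \emph{positions} $(k,j)$, where $0\le k<\ell$ and $1\le j\le n_k$, in lexicographic order. The color of $a=(k,j)$ is $k(a):=k$. Thus $\C^n=\bigoplus_kV_k$ with $\dim V_k=n_k$.

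Let $G:=\prod_kGL(V_k)$, and define $\deg z^iE_{ba}:=\ell i+k(b)-k(a)$. Then $\gn=\gn_0\oplus\gu$, where $\gn_0$ is the lower triangular nilpotent subalgebra of $\mathrm{Lie}\,G$ and $\gu$ is the part of positive degree. The Lie algebra $\gu$ is generated by $\gu_1=\bigoplus_k\mathrm{Hom}(V_k,V_{k+1})$. Put $\gp:=\mathrm{Lie}\,G\oplus\gu$. Let $\mathcal C$ be the category of graded $\gp$-modules whose graded pieces are rational $G$-modules. Let $V_\eta\in\mathcal C$ be the simple $G$-module of highest weight $\eta$, placed in degree zero.

For an $\ell$-partition $\la$, let $\la'\in\Z^n$ be the vector whose $(k,j)$-entry is the length of the $j$-th column of $\la^{(k)}$.

Let $\zeta\in\mu_\ell$ act on $V_k$ by $\zeta^{-k}$, and let $\mathsf{sgn}$ be the sign character of $\Sym_m$, inflated to $W$. For a graded $A$-module $M$ we put
$$\WS(M):=\bigl((\C^n)^{\otimes m}\otimes M\otimes\mathsf{sgn}\bigr)^W\in\mathcal C .$$
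An element $z^iY\in\gp$ of degree $d$ acts by $\sum_jY_j\otimes X_j^d$, where $Y_j$ is the matrix $Y$ acting on the $j$-th tensor factor. Classical Schur--Weyl duality gives $\WS(L_\la)=V_{\la'}$.

The weight spaces of $\WS(M)$ are described as follows. Let $\pi$ be a map from $\{1,\dots,m\}$ to the positions, and put $k_i=k(\pi(i))$. Symmetrizing $\ve_{\pi(1)}\otimes\dots\otimes\ve_{\pi(m)}\otimes y$ gives an isomorphism
\begin{equation}\label{eq:wt}
\{y\in1_\bk M\mid y\text{ is alternating on each fibre of }\pi\}\ \cong\ \WS(M)_{\sum_i\ve_{\pi(i)}} .
\end{equation}

For any $N\in\mathcal C$ we define the sum of weight spaces
$$\SW(N):=\bigoplus_{\bk}N_{\ve_{(k_1,1)}+\dots+\ve_{(k_m,m)}} .$$
Let $1_\bk$ act as the projection to the $\bk$-th summand. Let $X_i$ act on that summand by $x_{(k_i+1,i),(k_i,i)}$. Let $w\in\Sym_m$ act by $\mathsf{sgn}(w)$ times the element of $G$ that permutes the first $m$ basis vectors of every $V_k$ according to $w$. The operators $X_i$ involve disjoint indices, so they commute, and $\SW(N)$ is a graded $A$-module.

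Both functors are exact, and (\ref{eq:wt}) gives $\SW\circ\WS\cong\mathrm{id}$. On polynomial $G$-modules of degree $m$, the functor $\SW$ is the classical Schur equivalence with $W$-modules, twisted by $\mathsf{sgn}$.

\begin{lem}\label{lem:gen}
Let $N\in\mathcal C$ be polynomial of degree $m$ as a $G$-module. Then $N$ is generated in degree zero if and only if $\SW(N)$ is.
\end{lem}

\begin{proof}
If the degree zero part generates a proper submodule of $N$, then $\SW$ sends this submodule to a proper submodule of $\SW(N)$ containing the degree zero part. This proves one implication.

For the converse, let $N'\subset N$ be the graded $G$-submodule with $\SW(N')=\sum_iX_i\SW(N)$. Since $\gu_1$ generates $\gu$, it suffices to prove $\gu_1N\subset N'$. Equivalently, we show for each $k$ that the $G$-map
$$V_{k+1}\otimes N\longrightarrow V_k\otimes(N/N'),\qquad\ve_b\otimes y\mapsto\sum_{k(a)=k}\ve_a\otimes x_{ba}y,$$
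vanishes. The source is polynomial of degree $m+1\le\min_kn_k$. It is therefore generated by its weight spaces of weights $\sum_{i=1}^{m+1}\ve_{(k_i,i)}$. After applying permutation matrices, we see that it is generated by the vectors $\ve_b\otimes y$ with $b=(k+1,m+1)$ and $y\in1_\bk\SW(N)$.

For such a vector, polynomiality gives $x_{ba}y=0$ unless $a=(k,i)$ with $i\le m$ and $k_i=k$. In that case the weight of $y$ vanishes at $b$ and at $(k+1,i)$. So the transposition of these two positions fixes $y$, and it sends $x_{ba}y$ to $X_iy\in N'$. Hence $x_{ba}y\in N'$.
\end{proof}

For $N\in\mathcal C$, the Chevalley--Eilenberg complex of $\gu$ with coefficients in $N$ is a complex of semisimple $G$-modules. It follows that
\begin{equation}\label{eq:HS}
H_i(\gn,N)\cong\bigoplus_{j}H_{i-j}(\gn_0,H_j(\gu,N)).
\end{equation}
The standard projective resolution $U(\gu)\otimes\wedge^\bullet\gu\otimes N$ in $\mathcal C$ gives
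\begin{equation}\label{eq:extC}
\ext^i_{\mathcal C}(N,V_\eta)\cong\hom_G(H_i(\gu,N),V_\eta).
\end{equation}

\begin{prop}\label{prop:ext}
If $\ext_A^i(M,L_\mu)\ne0$, then $\mu'$ is a weight of $H_i(\gn,\WS(M))$.
\end{prop}
\begin{proof}
Exact functors act on Yoneda extensions. Since $\SW\circ\WS\cong\mathrm{id}$, the map $\ext^i_A(M,L_\mu)\to\ext^i_{\mathcal C}(\WS(M),V_{\mu'})$ is injective. Now use (\ref{eq:extC}), (\ref{eq:HS}) and $H_0(\gn_0,V_{\mu'})=\C_{\mu'}$.
\end{proof}

\section{Kostka polynomials attached to symbols}
From now on $r\ge1$. Define $\rho\in\R^n$ and $\xi_\la\in\R^n$ by
$$\rho_{(k,j)}:=-\frac{s_k+j}{r},\qquad\xi_\la:=\la'+\rho .$$
The number $\nu_\gamma(\xi_\la)-\nu_\gamma(\rho)$ counts the boxes of $\la$ of content less than $-r\gamma$. Therefore
\begin{equation}\label{eq:orders}
\mu\preceq\la\iff\xi_\mu\preceq\xi_\la,\qquad\qquad\mu\prec\la\iff\xi_\mu\prec\xi_\la .
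\end{equation}

\subsection{Kostka systems and positivity}
\begin{prop}\label{prop:id}
We have $\WS(K_\la)\otimes\C_\rho\cong\M(\xi_\la)$ as $\mathfrak b$-modules.
\end{prop}

\begin{proof}
Put $N:=\WS(K_\la)$ and $\xi:=\xi_\la$. By Lemma \ref{lem:gen}, $N$ is generated over $\gn$ by the highest weight vector $v$ of $N_0=V_{\la'}$.

The entries of $\rho$ strictly decrease within each color. Hence a weight $\eta\neq\mu'$ of $V_{\mu'}$ satisfies $|\eta+\rho|<|\xi_\mu|$. By (\ref{eq:orders}) and the definition of $K_\la$, every weight $\eta$ of the $\mathfrak h$-module $N/\C v$ satisfies $|\eta+\rho|<|\xi|$. On the other hand, for $j\ge1$ we have
\begin{equation}\label{eq:norm}
|\xi+j(\ve_b-\ve_a)|\ge|\xi|\qquad\text{whenever}\qquad j\ge\xi_a-\xi_b .
\end{equation}
So $v$ satisfies (\ref{eq:rel}), and we obtain a surjection $\M(\xi)\to N\otimes\C_\rho$.

Suppose that its kernel is non-zero. Choose a weight $\eta+\rho$ of the $\gn$-coinvariants of the kernel. Then $\eta+\rho\prec\xi$ by Theorem \ref{thm:tri}(1) and (\ref{eq:top}). By the long exact sequence and (\ref{eq:HS}), $\eta$ is a weight of
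$$H_1(\gn,N)\cong H_1(\gn_0,V_{\la'})\oplus H_0(\gn_0,H_1(\gu,N)).$$
By Kostant's theorem \cite{Kos61}, the weights of the first summand are $\la'+j(\ve_{a+1}-\ve_a)$, where $a$ and $a+1$ have the same color and $j=\la'_a-\la'_{a+1}+1$. Since $r\ge1$, we have $\xi_a-\xi_{a+1}=j-1+1/r\le j$. So (\ref{eq:norm}) excludes these weights.

Hence $V_\eta$ occurs in $H_1(\gu,N)$, necessarily in a positive degree. For each $k$, the relation $\eta+\rho\le\xi$ and (\ref{eq:align}) give
$$\eta_{(k,n_k)}\ \ge\ \min_a\xi_a-\rho_{(k,n_k)}\ \ge\ \min_a\rho_a-\rho_{(k,n_k)}\ >\ -\frac1r\ \ge\ -1 .$$
Thus $\eta$ is a polynomial weight. That is, $\eta=\mu'$ for an $\ell$-partition $\mu$ of $m$, and $\mu\prec\la$ by (\ref{eq:orders}).

By (\ref{eq:extC}), there is a non-split extension $\widetilde N$ of $N$ by a copy of $V_{\mu'}$ in positive degree. It is polynomial and generated in degree zero. By Lemma \ref{lem:gen}, $\SW(\widetilde N)$ is a quotient of $P_\la$. It is an extension of $K_\la$ by $L_\mu$, which contradicts the maximality of $K_\la$.
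\end{proof}

\begin{thm}\label{thm:K}
Let $p$ be any divisor of $\ell$, and let $\chi\in\Irr W_p$. The module $K_\chi$ is finite-dimensional, and $\ext^\bullet_{A_p}(K_\chi,L_\psi)=0$ unless $\psi\succeq\chi$.
\end{thm}

\begin{proof}
Let $p=1$. Finite-dimensionality follows from Propositions \ref{prop:wall} and \ref{prop:id}. If $\ext^\bullet_A(K_\la,L_\mu)\ne0$, then $\xi_\mu$ is a weight of $H_\bullet(\gn,\M(\xi_\la))$ by Propositions \ref{prop:ext} and \ref{prop:id}. Theorem \ref{thm:tri}(2) and (\ref{eq:orders}) give $\mu\succeq\la$.

Now let $p$ be arbitrary. The module $K_\la$ is the quotient of $P_\la$ by the $\C[X]$-span of the isotypic components of positive degree whose labels are not $\prec\la$. This sum of isotypic components is the same for $W$ and for $W_p$. Hence the restriction of $K_\la$ to $A_p$ is the direct sum of the $K_\chi$, taken over the constituents $L_\chi$ of $L_\la$. The assertion follows from the case $p=1$ and (\ref{eq:tor}).
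\end{proof}

\begin{thm}\label{thm:pos}
For every admissible subdivision of $\Irr W_p$, the solution of $(\ref{eq:LS})$ is
$$K^-_{\psi,\chi}=[K_\chi:L_\psi]_q,\qquad K^+_{\psi,\chi}=[\check K_{\chi^\vee}:L_{\psi^\vee}]_q .$$
These lie in $\Z_{\ge0}[q]$, do not depend on the subdivision, and vanish unless $\psi=\chi$ or $\psi\prec\chi$.
\end{thm}

\begin{proof}
Define two matrices by
$$K_{\psi,\chi}:=[K_\chi:L_\psi]_q,\qquad T_{\psi,\chi}:=\sum_i(-1)^i[\mathrm{Tor}^{\C[X]}_i(\C,K_\chi):L_\psi]_q .$$
Minimal projective resolutions give $K=\Omega T$. The matrix $K$ is block upper triangular with identity diagonal blocks. By Theorem \ref{thm:K} and (\ref{eq:tor}), the matrix $T$ is block lower triangular, and it is the identity modulo $q$. Hence $\Omega=KT^{-1}$ is a factorization of the form (\ref{eq:LS}), and $K^-=K$ by uniqueness.

We have $\Omega_{\chi,\psi}=\Omega_{\psi^\vee,\chi^\vee}$. So the transpose of (\ref{eq:LS}) is the same equation for the dual datum, with dualized labels. This gives the formula for $K^+$.
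\end{proof}

The anti-involution of $A_p$ that fixes each $X_i$ and inverts the group elements makes the graded dual $M^*$ of a finite-dimensional module into an $A_p$-module.

\begin{cor}\label{cor:orth}
We have $\ext^\bullet_{A_p}(K_\chi,(\check K_{\psi^\vee})^*)=0$ unless $\chi\sim\psi$. Thus the modules $K_\chi$ and $\check K_\chi$ form a Kostka system in the sense of \cite{Kat15}, for every admissible subdivision.
\end{cor}

\begin{proof}
The composition factors of $(\check K_{\psi^\vee})^*$ have labels $\preceq\psi$. So non-vanishing implies $\chi\preceq\psi$ by Theorem \ref{thm:K}. Using $\ext^\bullet(M,N^*)\cong\ext^\bullet(N,M^*)$ and the dual datum, we also get $\psi\preceq\chi$.

Moreover, $\ext^1(K_\chi,L_\psi)=0$ whenever $\psi$ lies in an earlier block than $\chi$. Hence $K_\chi$ is the largest quotient of $P_\chi$ whose positive part involves only earlier blocks, as the definition in \cite{Kat15} requires. The same holds for $\check K_\chi$.
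\end{proof}

\begin{rem}
By Proposition \ref{prop:id}, the sum $\sum_\mu K^-_{\mu,\la}(q)\,\mathrm{ch}\,V_{\mu'}$ is the graded character of $\M(\xi_\la)\otimes\C_{-\rho}$. Iterating (\ref{eq:ses}), in which the submodule is shifted by $d\cdot\deg x_{ba}$, expands it into monomials as a sum without cancellation over paths in the quantum Bruhat graph.
\end{rem}

\subsection{Degrees}
\begin{thm}\label{thm:deg}
If $r$ and all $s_k$ are integers, then $K_\chi$ vanishes in degrees greater than $\sa(\chi)$. Consequently $\deg K^\pm_{\psi,\chi}\le\sa(\chi)$.
\end{thm}

\begin{proof}
By restriction and by passing to the dual datum, it suffices to treat $K_\la$ for $p=1$. Put $\xi:=\xi_\la$. Number the boxes of $\la$ by $1,\dots,m$, and let $k_i$ be the color of box $i$. We identify each column, possibly empty, with its position. Let $v\in1_\bk L_\la$ be a non-zero vector that is alternating in each column. Under (\ref{eq:wt}) it is the highest weight vector of $V_{\la'}$.

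Since $K_\la=\C W\cdot\C[X]v$, we must show that $X^{\mathbf g}v\ne0$ implies $\sum_ig_i\le\sa(\la)$. We say that box $i$ \emph{visits} the colors $k_i+1,\dots,k_i+g_i$. Then $\sum_ig_i$ is the total number of visits.

The proof of Proposition \ref{prop:id} showed that
\begin{equation}\label{eq:van}
\text{$\WS(K_\la)$ has no weight $\eta$ with $|\eta+\rho|\ge|\xi|$ in positive degree.}
\end{equation}
By (\ref{eq:wt}), it follows that the symmetric polynomials without constant term in the $X_i^\ell$, for $i$ in a fixed column, kill $v$. We shall also use that the ideal generated by such symmetric polynomials in $N$ variables contains all monomials of degree greater than $\binom N2$.

For a position $a=(k,j)$ put $\gamma_a:=-r\xi_a=s_k+j-r\la'_a$. This strictly increases with $j$, and it is the content of the bottom box when the column is non-empty.

Fix an integer $\gamma$ that equals $\gamma_a$ for some non-empty column $a$. Let $T$ be the set of colors that have a non-empty column with $\gamma_a=\gamma$. For $k\in T$, let $a_k$ be that column and $N_k$ its length. Let $B$ be the set of boxes in these columns. For every color $k$, let $b_k=(k,j_k)$ be the first position of color $k$ with $\gamma_{b_k}\ge\gamma$, and put
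$$J_k:=\#\{i\ge1\mid s_k+j_k-ri>\gamma\}.$$
As $\varkappa$ is large, $b_k$ exists and is not the last position of its color. For $k\in T$ we have $b_k=a_k$ and $J_k=N_k-1$.

\emph{(a) The boxes of $B$ pay at most $\binom{|B|}2$ visits to $T$.} Consider the part of $K_\la$ on which all $i\in B$ have colors in $T$. On it, let $Y_i$ $(i\in B)$ act as the least positive power of $X_i$ that brings the color of $i$ back to $T$. The operators $Y_i$ commute, and they are permuted by the symmetric group of $B$.

Let $\omega$ be the antisymmetrization of $v$ over $B$. Its $1_\bk$-component is a non-zero multiple of $v$. Let $f$ be a symmetric polynomial without constant term. Under (\ref{eq:wt}), each color component of $f(Y)\omega$ has a weight $\la'+\beta$, where $\beta$ has sum zero and is supported on the $a_k$. All the $\xi_{a_k}$ are equal, so $(\xi,\beta)=0$. Thus $f(Y)\omega=0$ by (\ref{eq:van}).

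Hence the monomials in $Y$ of degree greater than $\binom{|B|}2$ kill $\omega$. They also kill $v$, since a monomial in $Y$ permutes the colorings bijectively. Now $X^{\mathbf g}v$ is obtained by applying a monomial in $X$ to $Y^{\mathbf f}v$, where $f_i$ is the number of visits of $i$ to $T$. This proves (a).

\emph{(b) For $k\in T$ and $k'\notin T$, the boxes of $a_k$ pay at most $\sum_{u=0}^{N_k-1}\max(0,J_{k'}-u)$ visits to $k'$.} Write $a=a_k$ and $b=b_{k'}$, and let $c$ be the last position of color $k'$. The column $c$ is empty, and the definitions give $J_{k'}=\la'_b+e_{ba}(\xi)$. In $\WS(K_\la)$ we have
$$x_{cb}^{\la'_b+1}v=0,\qquad x_{ba}^{e_{ba}(\xi)+1}v=0,\qquad x_{ca}=[x_{cb},x_{ba}].$$
So $x_{ca}^{J_{k'}+1}v=0$ by Lemma \ref{lem:sl3}. Let $0<d<\ell$ be congruent to $k'-k$. By (\ref{eq:wt}), we obtain $\prod_{i\in I}X_i^d\cdot v=0$ for every set $I$ of $J_{k'}+1$ boxes in the column $a$.

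We may assume that $\mathbf g$ is supported on this column. The number of visits to $k'$ depends only on $\sum_ig_i$ and on the residues of the $g_i$ modulo $\ell$. Keeping these fixed, and keeping $X^{\mathbf g}v\ne0$, choose $\mathbf g$ so that $S:=\{i\mid g_i\ge d\}$ is as large as possible. Then $|S|\le\min(N_k,J_{k'})$. The number of visits is $|S|+\sum_{i\in S}f_i$, where $f_i:=\lfloor(g_i-d)/\ell\rfloor$.

Suppose that $\sum_{i\in S}f_i>\binom{|S|}2$. Then $\prod_{i\in S}X_i^{\ell f_i}$ lies in the ideal of $\C[X_i^\ell\mid i\in a]$ generated by the symmetric polynomials without constant term and by the $X_i^\ell$ with $i\notin S$. So $X^{\mathbf g}v$ is a linear combination of vectors of the same kind with larger $S$, a contradiction. There are therefore at most $\binom{|S|+1}2$ visits, which implies (b).

\emph{(c) Comparison with $\sa$.} Let $\la_{<\gamma}$ and $\la_{\le\gamma}$ be the $\ell$-partitions formed by the columns with $\gamma_a<\gamma$ and with $\gamma_a\le\gamma$. By integrality, $s_k+j_k-1-rJ_k\ge\gamma$ whenever $J_k\ge1$. The minimality of $j_k$ then shows that the first $J_k$ rows of color $k$ in $\la_{<\gamma}$ have length $j_k-1$. The symbol entry of the $i$-th such row is thus at least $\gamma+r(J_k-i)$. Hence, for integers $u\ge0$,
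$$n_{\la_{<\gamma}}(\gamma+ru)\ \ge\ \sum_k\max(0,J_k-u).$$

In passing to $\la_{\le\gamma}$, the value at $\gamma+ru$ increases by $m_u:=\#\{k\in T\mid N_k>u\}$, and the values at the other integers do not change. Note that $\sum_{k\in T}\max(0,J_k-u)=\sum_{u'>u}m_{u'}$. So (\ref{eq:a}) gives
\begin{align*}
\sa(\la_{\le\gamma})-\sa(\la_{<\gamma})&=\sum_{u\ge0}\left[m_u\,n_{\la_{<\gamma}}(\gamma+ru)+\binom{m_u}2\right]\\
&\ge\binom{|B|}2+\sum_{k\in T}\ \sum_{k'\notin T}\ \sum_{u=0}^{N_k-1}\max(0,J_{k'}-u).
\end{align*}
By (a) and (b), the right-hand side bounds the number of all visits paid by the boxes of $B$. Summing over $\gamma$ gives $\sum_ig_i\le\sa(\la)$.
\end{proof}

\section{Examples}
\subsection{$m=1$, $p=1$}
Label $\Irr W$ by the colors. We have $k'\prec k$ if and only if $s_{k'}>s_k$. The module $K_k$ is uniserial, and for $0<d<\ell$ we get
$$K^-_{k+d,k}=\begin{cases}q^d&\text{if }s_{k+1},\dots,s_{k+d}>s_k,\\0&\text{otherwise,}\end{cases}\qquad
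K^+_{k-d,k}=\begin{cases}q^d&\text{if }s_{k-1},\dots,s_{k-d}>s_k,\\0&\text{otherwise.}\end{cases}$$
In general the socle of $K_k$ is not the trivial representation. So the description of dual modules as quotients of $\C[X]$, proved in \cite{Kat24} for the limit symbols, does not extend to all symbols.

\subsection{$\ell=m=2$: the bound $r\ge1$ is sharp}\label{ss:sharp}
Let $p=1$, and put
$$\mathbf 1=((2),\emptyset),\quad\epsilon=((1^2),\emptyset),\quad\delta=(\emptyset,(2)),\quad\theta=((1),(1)),\quad\tau=(\emptyset,(1^2)).$$
In this order, with $y:=q+q^3$, we have
$$(1-q^2)(1-q^4)\,\Omega=\begin{pmatrix}1&q^2&q^2&y&q^4\\ q^2&1&q^4&y&q^2\\ q^2&q^4&1&y&q^2\\ y&y&y&(1+q^2)^2&y\\ q^4&q^2&q^2&y&1\end{pmatrix}.$$

Let $0<r<1$ and $\bs=(t,0)$ with $r<t<1$. Comparing contents gives $\mathbf 1,\epsilon,\delta\prec\theta\prec\tau$. The last two blocks are therefore $\{\theta\}$ and $\{\tau\}$, and (\ref{eq:LS}) yields
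$$K^\pm_{\delta,\theta}=\frac{y-q^2y}{(1+q^2)^2-y^2}=\frac{q}{1+q^2}.$$
This is not a polynomial.

For the finite symbols of step $r=0$ with $\bs=0$, the similarity classes are $\{\mathbf 1,\delta\}$ and $\{\epsilon,\theta,\tau\}$, with $\sa$-values $0$ and $1$. Solving (\ref{eq:LS}) gives
$$(K^\pm_{\mathbf 1,\epsilon},K^\pm_{\mathbf 1,\theta},K^\pm_{\mathbf 1,\tau})=(0,\,q,\,-q^2),$$
so positivity fails here too.

{\footnotesize
\begin{thebibliography}{99}
\bibitem{BF14} R.~Bezrukavnikov and M.~Finkelberg. Wreath Macdonald polynomials and the categorical McKay correspondence. \emph{Camb. J. Math.} 2 (2014), 163--190.
\bibitem{BFP99} F.~Brenti, S.~Fomin and A.~Postnikov. Mixed Bruhat operators and Yang--Baxter equations for Weyl groups. \emph{Int. Math. Res. Not.} 1999, no.~8, 419--441.
\bibitem{FL99} B.~Feigin and S.~Loktev. On generalized Kostka polynomials and the quantum Verlinde rule. \emph{Amer. Math. Soc. Transl. Ser. 2}, 194 (1999), 61--79.
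\bibitem{FKM22} E.~Feigin, A.~Khoroshkin and I.~Makedonskyi. Duality theorems for current groups. \emph{Israel J. Math.} 248 (2022), 441--479.
\bibitem{FKM23} E.~Feigin, A.~Khoroshkin and I.~Makedonskyi. Parahoric Lie algebras and parasymmetric Macdonald polynomials. arXiv:2311.12673.
\bibitem{FKMO} E.~Feigin, A.~Khoroshkin, I.~Makedonskyi and D.~Orr. Peter--Weyl theorem for Iwahori groups and highest weight categories. arXiv:2307.02124.
\bibitem{FM17} E.~Feigin and I.~Makedonskyi. Generalized Weyl modules, alcove paths and Macdonald polynomials. \emph{Selecta Math.} 23 (2017), 2863--2897.
\bibitem{FMO18} E.~Feigin, I.~Makedonskyi and D.~Orr. Generalized Weyl modules and nonsymmetric $q$-Whittaker functions. \emph{Adv. Math.} 330 (2018), 997--1033.
\bibitem{FI18} M.~Finkelberg and A.~Ionov. Kostka--Shoji polynomials and Lusztig's convolution diagram. \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} 13 (2018), 31--42.
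\bibitem{GM99} M.~Geck and G.~Malle. On special pieces in the unipotent variety. \emph{Experiment. Math.} 8 (1999), 281--290.
\bibitem{Hu18} Y.~Hu. Higher cohomology vanishing of line bundles on generalized Springer resolution. \emph{Funct. Anal. Appl.} 52 (2018), 214--223.
\bibitem{Kat15} S.~Kato. A homological study of Green polynomials. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 1035--1074.
\bibitem{Kat17} S.~Kato. An algebraic study of extension algebras. \emph{Amer. J. Math.} 139 (2017), 567--615.
\bibitem{Kat24} S.~Kato. Kostka polynomials of $G(\ell,1,m)$. arXiv:2404.06268.
\bibitem{Kos61} B.~Kostant. Lie algebra cohomology and the generalized Borel--Weil theorem. \emph{Ann. of Math.} 74 (1961), 329--387.
\bibitem{Len12} C.~Lenart. From Macdonald polynomials to a charge statistic beyond type $A$. \emph{J. Combin. Theory Ser. A} 119 (2012), 683--712.
\bibitem{Mal95} G.~Malle. Unipotente Grade imprimitiver komplexer Spiegelungsgruppen. \emph{J. Algebra} 177 (1995), 768--826.
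\bibitem{Sho01} T.~Shoji. Green functions associated to complex reflection groups. \emph{J. Algebra} 245 (2001), 650--694.
\bibitem{Sho02} T.~Shoji. Green functions associated to complex reflection groups, II. \emph{J. Algebra} 258 (2002), 563--598.
\bibitem{Sho04} T.~Shoji. Green functions attached to limit symbols. \emph{Adv. Stud. Pure Math.} 40 (2004), 443--467.
\bibitem{Sho18a} T.~Shoji. Kostka functions associated to complex reflection groups and a conjecture of Finkelberg--Ionov. \emph{Sci. China Math.} 61 (2018), 353--384.
\bibitem{Sho18b} T.~Shoji. Generalized Green functions associated to complex reflection groups. arXiv:1807.02677.
\end{thebibliography}}
\end{document}
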